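\documentclass[aps,prd,onecolumn,amsmath,amssymb]{revtex4}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Cin}{C_{\rm in}}
\newcommand{\Cout}{C_{\rm out}}
\newcommand{\qed}{\hfill$\Box$}

\begin{document}

\title{Evaporation of the dynamical horizon formed by scalar field collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that large black holes formed by the spherical collapse of a massless scalar field evaporate according to Hawking's law, when the back reaction is described by the Polyakov stress tensor.
The incoming pulse has compact support and may have any amplitude and shape for which the classical solution contains a trapped sphere.
We show that the nonlinear semiclassical solution exists until the horizon radius is a fixed multiple of the Planck length, and we derive the equation for the mass of the dynamical horizon with controlled errors.
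For $N$ quantum fields the lifetime is asymptotic to $256\pi M_f^3/N\hbar$, where $M_f$ is the final mass of the classical black hole.
At the end of this time the metric approaches the Minkowski metric outside a core of Planck size.
\end{abstract}
\maketitle

\section{Introduction}

A black hole radiates \cite{H}, and if the luminosity of a static hole can be used at each instant, its mass obeys $\dot M\propto -M^{-2}$ \cite{Page}.
To justify this rule one has to control the Einstein equation with a quantum source for a time of order $M^3/\hbar$, during which the mass changes by an arbitrarily large factor.

Hiscock \cite{Hisc} prescribed a Vaidya metric and computed the quantum flux on it.
Bardeen \cite{Bar} and Massar \cite{Mas} obtained the law from the semiclassical equation for a slowly varying Schwarzschild hole with no classical radiation around it.
Sawayama \cite{Saw} inserted the flux of Candelas \cite{C} into the dynamical horizon equation of Ashtekar and Krishnan \cite{AK}.
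He found a transcendental equation for the mass, with Minkowski spacetime as the final state.
In that work, however, the metric is assumed, the flux is that of a static hole, and the field equation is used only on the horizon.
Lowe \cite{Lowe} and Parentani and Piran \cite{PP} solved the back reaction problem numerically for null matter with a two-dimensional stress tensor; see also Varadarajan \cite{Var}.
Meda, Pinamonti, Roncallo and Zangh\`i \cite{MPRZ} showed that the four-dimensional trace anomaly drives a mass loss in a given solution, under an averaged energy inequality.
Recently del R\'io and Mara\~n\'on-Gonz\'alez \cite{dRM} found a four-dimensional evaporating solution to first order in $\hbar$, and Lowe and Thorlacius \cite{LT} evolved a null shell numerically in anomaly induced gravity.

The work closest to ours is that of Ayal and Piran \cite{AP}, who evolved a collapsing scalar field together with the two-dimensional stress tensor.
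Sorkin and Piran \cite{SP} treated charged collapse numerically.
Ayal and Piran observed that the reflected scalar field and its tail can mask the quantum flux.
They chose data for which this effect is weak, and followed the loss of a quarter of the mass.
We know of no proof that a black hole formed in this way evaporates.

Here we give such a proof for the equations of \cite{AP}, in their unregularized form.
Every compactly supported pulse that classically forms a black hole of mass $M_f$ leads, when $\hbar/M_f^2$ is small enough, to a dynamical horizon with
\[
M(v)^3=M_f^3\,(1+o(1))-\frac{N\hbar}{256\pi}\,v ,
\]
and the solution persists until $M$ is of Planck order.
No adiabatic approximation is made, and the scalar field need not be weak.
The difficulty is that the scalar field keeps scattering back towards the hole, and a remainder which is negligible at first could outweigh the hole near the end.
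We control it by a scale invariant norm on ingoing light cones, which turns out to decrease monotonically.

Section \ref{sec2} recalls the dynamical horizon equation.
Section \ref{sec3} states the model and writes it in Vaidya coordinates.
In section \ref{sec4} we treat first the scalar field alone and then the Hawking radiation, and arrive at the main theorem.
Section \ref{sec5} compares the result with earlier ones and describes its limits.

\section{Dynamical Horizon}\label{sec2}

We set Newton's constant and the speed of light to one and write
\begin{equation}
ds^2=-e^{2\rho}du\,dv+r^2d\Omega^2 .
\end{equation}
Subscripts $u,v,r,s$ on scalar functions denote derivatives, and a dot denotes $d/dv$.
The Misner--Sharp mass $m$ is defined by $1-2m/r=-4e^{-2\rho}r_ur_v$.

\medskip\noindent
{\it Definition}. A {\it dynamical horizon} is a hypersurface foliated by symmetry spheres on which $r_v=0$ and $r_u<0$.
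\medskip

The original definition \cite{AK} requires the hypersurface to be spacelike, and the timelike case was considered in \cite{AG,Saw}.
Since accretion and evaporation compete in our problem, we impose no condition on the signature and determine it afterwards.

Let $2M(v)$ be the radius of the horizon, so that $M=m$ on it.
There the Raychaudhuri equation reads $r_{vv}=-4\pi rT_{vv}$.
Differentiating $r_v=0$ along the horizon, we obtain, wherever $r_{uv}\neq0$,
\begin{equation}
\dot M=2\pi r\,\frac{r_u}{r_{uv}}\,T_{vv}. \label{AKlaw}
\end{equation}
This is the spherical, differential form of the Ashtekar--Krishnan equation.
The induced metric has $vv$ component $-2e^{2\rho}\dot M/r_u$, so the horizon is timelike exactly where $\dot M<0$.
Equation (\ref{AKlaw}) is exact but not closed, because its right hand side depends on the solution outside the horizon.
Our task is to estimate this side for the whole life of the hole.

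\section{Vaidya Spacetime with Back Reaction}\label{sec3}

The classical matter is a massless scalar field, normalized by $8\pi T_{\mu\nu}=2\nabla_\mu\phi\nabla_\nu\phi-g_{\mu\nu}(\nabla\phi)^2$.
To it we add the stress tensor of $N$ two-dimensional conformal fields in the vacuum defined by $u$ and $v$ \cite{DFU,Pol}, divided by the area of the sphere:
\begin{equation}
4\pi r^2\langle T_{uu}\rangle=P(\rho_{uu}-\rho_u^2),\qquad
4\pi r^2\langle T_{vv}\rangle=P(\rho_{vv}-\rho_v^2),\qquad
4\pi r^2\langle T_{uv}\rangle=-P\rho_{uv},\qquad
P=\frac{N\hbar}{12\pi}.
\end{equation}
The angular components vanish. The field equations are
\begin{equation}
\Big(\frac{r^2}{2}+P\rho\Big)_{uv}=-\frac{e^{2\rho}}{4},\qquad
\rho_{uv}=-\frac{r_{uv}}{r}-\phi_u\phi_v,\qquad
(r\phi)_{uv}=r_{uv}\phi , \label{evol}
\end{equation}
together with the constraint
\begin{equation}
rr_{uu}-2rr_u\rho_u+r^2\phi_u^2+P(\rho_{uu}-\rho_u^2)=0 \label{constr}
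\end{equation}
and its counterpart with $u$ replaced by $v$.
By (\ref{evol}) the left side of (\ref{constr}) is independent of $v$, so the constraints need only be imposed initially.

We give data on an ingoing segment $\Cin=\{v=0,\ 0\le u\le u_1\}$ and an outgoing cone $\Cout=\{u=0,\ v\ge0\}$, and put $\rho=0$ on both.
Thus $u$ and $v$ are affine parameters there, and the quantum fields start in the corresponding vacuum.
The constraints on the data reduce to the classical ones, $r_{uu}=-r\phi_u^2$ and $r_{vv}=-r\phi_v^2$, so that {\it the same data serve for every value of $P$}.
We take smooth $r>0$ and $\phi$ satisfying these constraints and two assumptions.
\begin{itemize}
\item[(D1)] On $\Cin$ we have $r_u<0$. On $\Cout$ we have $\phi=0$ and $r_v=1/2$ for all $v$ beyond some $v_*$.
\item[(D2)] The classical solution ($P=0$) is smooth on a rectangle $[0,u_t]\times[0,v_t]$, and $r_v(u_t,v_t)<0$.
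\end{itemize}
The value $1/2$ in (D1) normalizes $v$ as the advanced time at large radius.
In the classical solution $r_u<0$ everywhere, since $(rr_u)_v<0$, and so (D2) says that a trapped sphere occurs.
Christodoulou's criterion \cite{Chr91} provides large classes of such data which start from a regular centre.
The equations are invariant under $(u,v,r,P)\to(\lambda u,\lambda v,\lambda r,\lambda^2P)$.
Hence letting $P\to0$ with fixed data is the same as enlarging the data with fixed $\hbar$.

For $r^2>P$ the system (\ref{evol}) has the form $w_{uv}=f(w)+h(w)(w_u,w_v)$, with $w=(r,\rho,\phi)$ and $h(w)$ bilinear.
We use two standard facts about such systems, both obtained by iterating the integrated equation.
First, smooth data on two adjacent sides of a rectangle determine a unique smooth solution in a strip along either side.
The width of the strip depends only on the length of the side, a $C^1$ bound for the data and a lower bound for $r^2-P$.
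Second, if the solution for $P=0$ is smooth on a closed rectangle, then the solution for small $P$ exists there and converges to it in $C^1$ as $P\to0$.

Where $r_u<0$ we may use $(v,r)$ as coordinates, and the metric takes the general Vaidya form
\begin{equation}
ds^2=-Ga\,dv^2+2G\,dv\,dr+r^2d\Omega^2,\qquad G=-\frac{e^{2\rho}}{2r_u},\qquad a=2r_v,\qquad 1-\frac{2m}{r}=\frac aG .
\end{equation}
Here $\partial_r=r_u^{-1}\partial_u$.
The derivative along outgoing rays is $D=\partial_v|_u=\partial_v|_r+\frac12a\partial_r$, and
\begin{equation}
\partial_rD=D\partial_r+\tfrac12a_r\partial_r . \label{comm}
\end{equation}
We put
\begin{equation}
\kappa=2D\rho,\quad q=\rho_r,\quad \theta=rD\phi,\quad \zeta=r\phi_r,\quad y=\phi+\zeta,\quad X=ra+P\kappa,\quad \nu=\frac{rG}{r+Pq}.
\end{equation}
The quantity $\kappa$ is the surface gravity of the outgoing rays.
Equations (\ref{evol}) become
\begin{align}
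X_r&=G, \label{Xr}\\
\kappa_r&=-\frac{a_r}{r}-\frac{2\zeta\theta}{r^2}, \label{kr}\\
2\partial_rD(r\phi)&=a_r\phi,\qquad\text{or equivalently}\qquad \theta_r=-\frac{a\zeta}{2r}. \label{tr}
\end{align}
The constraint (\ref{constr}) reads $(r+Pq)G_r/G=\zeta^2+Pq^2+Pq_r$. It and its counterpart can be written as
\begin{align}
\frac{\nu_r}{\nu}&=\frac{\zeta^2+Pq^2+Pq/r}{r+Pq}, \label{nur}\\
Z:=Da-\kappa a&=-\frac{2\theta^2+PW}{r},\qquad W:=D\kappa-\tfrac12\kappa^2 . \label{Z}
\end{align}
With (\ref{comm}), equations (\ref{tr}) and (\ref{kr}) give the transport equations
\begin{gather}
2Dy=-a_r(y-\phi),\qquad 2D\zeta=-a_r\zeta-\frac{2\theta}{r}, \label{Dy}\\
2Dq=-a_r\Big(q+\frac1r\Big)-\frac{2\zeta\theta}{r^2}. \label{Dq}
\end{gather}
The dynamical horizon is the set $a=0$, and (\ref{AKlaw}) becomes
\begin{equation}
\dot M=\frac{\theta^2+\frac12PW}{ra_r}. \label{DH}
\end{equation}

A bar will denote the value on $\Cout$.
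On this cone $rr_u+P\rho_u=-r/2\nu$, and by (\ref{evol}) this quantity equals $(rr_u)(0,0)-v/4$ for every $P$.
Therefore, for $v>v_*$,
\begin{equation}
\bar\phi=\bar\theta=\bar\kappa=0,\qquad \bar a=1,\qquad \bar\nu=\frac{\bar r}{\bar r-2M_0}, \label{outer}
\end{equation}
where the constant $M_0$ is the initial Bondi mass of the classical solution.

A timelike horizon is a poor boundary for an initial value problem, because light rays cross it outwards.
We use instead the surface $\Sigma=\{X=0\}$, and call its radius $R(v)$.
Since $X=2D(r^2/2+P\rho)$, and $r^2/2+P\rho$ plays the role of the generalized entropy \cite{FPST}, $\Sigma$ is a Q-screen in the sense of \cite{BE}.
By (\ref{Xr}) it meets each ingoing cone at most once.
From (\ref{Z}) and $a=(X-P\kappa)/r$ we find
\begin{equation}
DX=\Big(\kappa+\frac{X-2P\kappa}{2r^2}\Big)X-\frac{P\kappa^2}{2}\Big(1-\frac{P}{r^2}\Big)-2\theta^2 . \label{DX}
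\end{equation}
On $\Sigma$ we have $DX=G(a/2-\dot R)$ and $a=-P\kappa/R$. Hence
\begin{equation}
\dot R=-\frac{P\kappa}{2R}+\omega,\qquad
\omega:=\dot R-\frac a2=\frac1G\Big[\frac{P\kappa^2}{2}\Big(1-\frac P{R^2}\Big)+2\theta^2\Big]\ge0 , \label{screen}
\end{equation}
with all quantities evaluated on $\Sigma$.

We work in the region $\cD=\{R(v)\le r\le\bar r(v)\}$.
Because $\omega\ge0$, an outgoing ray followed to the past from a point of $\cD$ stays in $\cD$.
Integrals in $r$ without limits run from $R$ to $\bar r$, and a subscript $\Sigma$ denotes the value at $r=R$.
For a weight $w(r)$ and a function $h$, an integration by parts gives
\begin{equation}
\frac{d}{dv}\int wh\,dr=\int\Big[wDh+\tfrac12(aw)_rh\Big]dr-\omega\,(wh)_\Sigma . \label{transport}
\end{equation}

\medskip\noindent
{\it Lemma 1}. Let the solution be smooth on the part of $\cD$ with $v_1\le v<V<\infty$.
Suppose that $G,\ 1/G,\ 1/(r^2-P),\ a,\ \kappa,\ q,\ \phi,\ \zeta$ and $\theta$ are bounded there, with $r^2>P$.
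Then the solution and $\Sigma$ extend beyond $v=V$.

\medskip\noindent
{\it Proof}. Integrating $2D\rho=\kappa$ bounds $\rho$.
Then $r_u=-e^{2\rho}/2G$ is bounded and bounded away from zero, and $(r,\rho,\phi)$ is bounded in $C^1$ in the coordinates $(u,v)$.
So from each cone $v<V$ the solution extends to a strip of fixed width, in which $r_u<0$ and $r^2>P$.
On the inner edge of the strip $X\le0$ by (\ref{DX}), while $X>0$ on $\Cout$.
Hence $\Sigma$ stays in the strip. \qed

\section{Dynamical Horizon Equation with Scalar Field and Hawking Radiation}\label{sec4}

We measure the scalar field on an ingoing cone by
\begin{equation}
\cE(v)=\int(\zeta^2+\phi^2)\frac{dr}{r},\qquad \cB(v)=\int(\zeta^2+\phi^2)\frac{dr}{r^2}.
\end{equation}
The norm $\cE$ is dimensionless, so its smallness has the same meaning for a large and for a small hole.

We begin with the scalar field alone.
That the classical black hole settles down is known in a much stronger form from Christodoulou \cite{Chr87} and Dafermos and Rodnianski \cite{DR05}.
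We give a short proof of the form we need.
The use of the variable $y$ goes back to Christodoulou, and the weight $r^{-3}$ is suggested by \cite{DR09}.

\medskip\noindent
{\it Lemma 2}. For $P=0$ the solution exists on $\cD$ for all $v\ge v_t$, and $R(v)$ increases to a finite limit $2M_f\le2M_0$.
The function $y$ is bounded on $\cD$, and $\cE(v_j)\to0$ along a sequence $v_j\to\infty$.

\medskip\noindent
{\it Proof}. By (D2), $\Sigma$ meets the cone $v=v_t$.
For $P=0$ we have $G_r/G=\zeta^2/r$ and $ra=\int_R^rG\,dr'$.
Thus $G$ increases with $r$, $0\le a\le G$, and $ra_r=G-a\ge0$.
Moreover $\dot R=2\theta_\Sigma^2/G_\Sigma$, $2m_r=(a/G)\zeta^2$ and $Dm=\theta^2/G$.
It follows that $R(v_t)\le R\le2m\le2M_0$ and $\int_{r\ge4M_0}\zeta^2dr\le4M_0$.

Let $I=\int\zeta^2r^{-3}dr$. By (\ref{transport}) and (\ref{Dy}),
\[
\dot I\le-\int\Big[\big(\tfrac12G+a\big)\zeta^2+2\theta\zeta\Big]\frac{dr}{r^4},\qquad
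2\theta=2\theta_\Sigma-\int_R^r\frac{a\zeta}{r'}dr' .
\]
The first part of $\theta$ is estimated by $2|\theta_\Sigma\zeta|\le\frac14G\zeta^2+4\theta_\Sigma^2/G\le\frac14G\zeta^2+2\dot R$.
For the second part put $h=\sqrt a\,|\zeta|$. Since $a$ increases with $r$, Hardy's inequality gives
\[
\int|\zeta|\Big(\int_R^r\frac{a|\zeta|}{r'}dr'\Big)\frac{dr}{r^4}
\le\int h\Big(\int_R^r\frac{h}{r'}dr'\Big)\frac{dr}{r^4}\le\frac23\int h^2\frac{dr}{r^4}.
\]
Therefore
\begin{equation}
\dot I+\frac14\int G\zeta^2\frac{dr}{r^4}\le\frac{2\dot R}{3R^3}. \label{mor}
\end{equation}
So $I$ is bounded, and $\int\zeta^2dr\le(4M_0)^3I+4M_0$ is bounded uniformly in $v$.

The function $\bar G$ is positive and continuous, and it tends to one.
Integrating inwards from $\Cout$, we obtain uniform bounds for $\ln G$, $a$, $\phi$ and $\theta$.
Because $a_r\ge0$, the first equation of (\ref{Dy}) shows that $|y|$ never exceeds the larger of $\sup|\phi|$ and its own supremum at $v=v_t$.
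Then (\ref{kr}) bounds $\kappa$, and the linear equation (\ref{Dq}) bounds $q$ on finite intervals of $v$.
Lemma 1 gives existence for all $v$.

By (\ref{mor}), $\int\zeta^2r^{-4}dr$ is integrable in $v$, so it tends to zero along a sequence $v_j\to\infty$.
By H\"older's inequality $\int\zeta^2r^{-1}dr$ and $\int\zeta^2r^{-1/2}dr$ tend to zero along the same sequence.
Finally, for $v>v_*$ the Cauchy--Schwarz inequality gives $\phi(r)^2\le2r^{-1/2}\int\zeta^2r'^{-1/2}dr'$. Hence $\cE(v_j)\to0$. \qed
\medskip

We now include the Hawking radiation, and choose the unit of length so that $2M_f=1$.
Take $v_j>v_*$, and let $u_j<u_t$ be the position of $\Sigma$ at $v=v_j$.
The classical solution is smooth on $[0,u_j]\times[0,v_j]$, and by local existence on a rectangle slightly longer in $u$.
For each $j$, the solution with small $P$ exists on this rectangle and is $C^1$ close to the classical one.
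Its surface $\Sigma$ crosses $v=v_j$ near $u_j$, because $X_u<0$.
We let $j$ tend to infinity sufficiently slowly as $P\to0$, and put $v_0=v_j$.
In this way we obtain $\delta=\delta(P)\to0$ and a constant $K\ge1$, independent of $P$, such that on the cone $v=v_0$
\begin{equation}
|R-1|\le\delta,\qquad \cE\le\delta^2,\qquad \frac1{\bar r}\le\delta,\qquad |y|\le K,\qquad \max(|q|,\bar r,v_0)\le P^{-1/10}. \label{start}
\end{equation}
In particular $\delta\ge P^{1/10}$.

For $v\ge v_0$ we use a continuity argument. Suppose that, on some interval starting at $v_0$,
\begin{equation}
L\sqrt P\le R\le2,\qquad v\le\frac4P,\qquad \cE\le\delta R,\qquad |y|\le2K,\qquad |q|\le2P^{-1/10}+6(R^3+Pr)^{-1/3}. \label{boot}
\end{equation}
These inequalities hold strictly at $v_0$.
The letters $C$ and $c$ denote positive absolute constants.
The symbol $o(1)$ denotes a quantity that may depend on the data and tends to zero with $P$, uniformly in $v$ and $r$.
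We put
\[
\epsilon=\frac{P}{R^2}\le L^{-2},\qquad \eta=\epsilon\ln\frac1\epsilon+o(1),
\]
and $O(\eta)$ means bounded by $C\eta$.
We fix $L$ as a large absolute constant and then take $P$ small, so that $\eta$ is as small as the finitely many estimates below require.

The first step locates the metric on each cone.

\medskip\noindent
{\it Lemma 3}. Under (\ref{boot}), and with $e:=r^2a_r-R$, we have
\begin{gather}
G=1+O(\eta),\qquad a=1-\frac Rr+O(\eta),\qquad |\kappa|\le\frac CR,\qquad \kappa_\Sigma=\frac{1+O(\eta)}{2R}, \label{L3a}\\
a_r\ge\frac{R}{2r^2},\qquad |e|\le C\eta r,\qquad \int\frac{e^2}{r^2}dr\le C\eta R, \label{L3b}\\
\int(\zeta^2+\phi^2)dr\le40M_0,\qquad \int|\zeta|\frac{dr}{r}=o(1),\qquad \theta=o(1),\qquad \zeta\theta=o(1). \label{L3c}
\end{gather}

\noindent
{\it Proof}. From (\ref{start}) and (\ref{boot}), $\bar r\le3/P$.
Integrating $(\phi^2)_r=2\phi\zeta/r$ from $\bar r$ gives $\phi^2\le\cE$, and hence $|\zeta|\le3K$.
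The bound on $q$ gives $P|q|/R\le6\epsilon+o(1)$ and
\[
\int\frac{Pq^2}{r}dr\le8P^{4/5}\ln\frac{\bar r}{R}+72P\int_R^\infty\frac{dr}{r(R^3+Pr)^{2/3}}\le C\eta ,
\]
where the last integral is split at $r=R/\epsilon$.
Since $\bar\nu=1+o(1)$, equation (\ref{nur}) shows that $\nu$ and $G=\nu(1+Pq/r)$ are both $1+O(\eta)$.

Put $\mu=r\nu-X$. By (\ref{Xr}) and (\ref{nur}),
\begin{equation}
\mu_r=\nu\,\frac{r\zeta^2+Pq^2(r-P/r)}{r+Pq},\qquad\text{so}\qquad \tfrac12\zeta^2\le\mu_r\le2(\zeta^2+Pq^2). \label{mu}
\end{equation}
The boundary values are $\mu_\Sigma=R\nu_\Sigma$ and $\bar\mu=2M_0\bar\nu\le4M_0$.
Hence $\int\zeta^2dr\le8M_0$, and Hardy's inequality gives $\int\phi^2dr\le32M_0$.
Two applications of the Cauchy--Schwarz inequality give $\int|\zeta|\,dr/r\le C(M_0\cE/R)^{1/4}=o(1)$.

Let $A$ be the maximum of $|a|$ on the cone. By (\ref{tr}), $|\theta|\le o(1)A$. Integrating (\ref{kr}) by parts,
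\begin{equation}
\kappa(r)=\frac1{\bar r}-\frac ar+\int_r^{\bar r}\frac{a+2\zeta\theta}{r'^2}dr' , \label{kappa}
\end{equation}
so $|\kappa|\le C(1+A)/R$.
On the other hand $ra=\int_R^rG\,dr'-P\kappa$, and thus $A\le2+C\epsilon(1+A)$, which forces $A\le3$.
This proves (\ref{L3c}) and the estimates of $a$ and $|\kappa|$.
Inserting the estimate of $a$ into (\ref{kappa}) and using $R/\bar r=o(1)$, we obtain $\kappa_\Sigma$.

Eliminating $\kappa_r$ between (\ref{Xr}) and (\ref{kr}) gives
\[
(r^2-P)a_r=\mu+P\Big(\nu q+\kappa+\frac{2\zeta\theta}{r}\Big).
\]
The last term is $O(\eta)R$, and $\mu\ge R\nu_\Sigma$. Therefore $r^2a_r=(1+O(\eta))\mu\ge R/2$.
Also $\mu=r\nu-\int_R^rG\,dr'=R+O(\eta)r$, which gives the pointwise bound on $e$.
By (\ref{mu}),
\[
|e|\le C\eta R+C(\mu_1+\mu_2),\qquad \mu_1=\int_R^r\zeta^2dr',\qquad \mu_2=P\int_R^rq^2dr' .
\]
Since $\mu_1\le\min(r\cE,8M_0)$, we have $\int\mu_1^2r^{-2}dr\le16M_0\cE=o(1)R$. By Hardy's inequality,
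\[
\int\frac{\mu_2^2}{r^2}dr\le4P^2\int q^4dr\le CP^{8/5}\bar r+\frac{CP}{R}\le C\eta R .
\]
This completes (\ref{L3b}). \qed
\medskip

The next step is the central one. Its constants do not depend on how far the hole has shrunk.

\medskip\noindent
{\it Lemma 4}. Under (\ref{boot}) we have $\dot\cE\le-c\cB$, and $\theta^2\le CR\cB$ for $R\le r\le2R$. Consequently
\begin{equation}
\cE\le\delta^2,\qquad \int_{v_0}^v\cB\,dv'\le C\delta^2,\qquad \cE\le\frac{CM_0}{v-v_0}. \label{decay}
\end{equation}

\noindent
{\it Proof}. Integrating $(\phi^2/r)_r$ from $\bar r$ gives $\phi^2\le2r\cB$. By (\ref{tr}) and (\ref{outer}),
\[
2\theta=-a\phi-\int_r^{\bar r}\frac{R+e}{r'^2}\,\phi\,dr' .
\]
The Cauchy--Schwarz inequality and Lemma 3 give the bound on $\theta^2$, and also
\begin{equation}
2\theta_\Sigma=-R\int\phi\,\frac{dr}{r^2}+O(\sqrt\eta)\sqrt{R\cB}. \label{thetaS}
\end{equation}

Because $y^2/r=(\zeta^2+\phi^2)/r+(\phi^2)_r$, we can write $\cE=\int y^2dr/r+\phi_\Sigma^2$.
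The derivative of the second term is $2\phi_\Sigma(\theta_\Sigma+\omega\zeta_\Sigma)/R$.
Applying (\ref{transport}) and (\ref{Dy}) to the first term, we obtain the exact identity
\[
\dot\cE=\int\Big[-ra_r\,y\zeta+\tfrac12(ra_r-a)y^2\Big]\frac{dr}{r^2}+\frac{2\phi_\Sigma\theta_\Sigma}{R}-\frac\omega R\big(\phi_\Sigma^2+\zeta_\Sigma^2\big).
\]
The last term is nonpositive.
Put $s=R/r$, and extend $\phi$ by zero to $0\le s\le R/\bar r$.
Then $\zeta=-s\phi_s$ and $R\cB=\int_0^1(\zeta^2+\phi^2)ds$.
By Lemma 3, $ra_r=s+O(\eta)$ and $a=1-s+O(\eta)$. With (\ref{thetaS}) this gives
\begin{equation}
\dot\cE\le-\frac QR+C\sqrt\eta\,\cB,\qquad Q=\int_0^1\Big[\tfrac12y^2-sy\phi+\phi_\Sigma\phi\Big]ds . \label{Q}
\end{equation}

Expanding both sides, one checks that
\begin{align*}
\tfrac12y^2-sy\phi+\phi_\Sigma\phi={}&\tfrac12\Big[\zeta+(1-2s)\phi+\big(\tfrac12+s\big)\phi_\Sigma\Big]^2+2s(1-s)\big(\phi-\tfrac12\phi_\Sigma\big)^2\\
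&+\partial_s\Big[-\tfrac12s^2\phi^2+\big(\tfrac12s+s^2\big)\phi_\Sigma\phi-\big(\tfrac18s+\tfrac12s^2\big)\phi_\Sigma^2\Big].
\end{align*}
The total derivative integrates to $\frac38\phi_\Sigma^2$.
Hence $\phi_\Sigma^2+\int_0^1[\zeta+(1-2s)\phi]^2ds\le CQ$.
For $\psi=e^{2s}\phi$ we have $\psi-s\psi_s=e^{2s}[\zeta+(1-2s)\phi]$ and
\[
\int_0^1(2\psi^2+s^2\psi_s^2)ds=\int_0^1(\psi-s\psi_s)^2ds+\psi(1)^2\le CQ .
\]
Thus $R\cB\le CQ$, and (\ref{Q}) gives $\dot\cE\le-c\cB$ for small $\eta$.

The first two estimates in (\ref{decay}) follow by integration.
For the third, (\ref{L3c}) and the Cauchy--Schwarz inequality give $\cE^2\le40M_0\cB$, so that $\dot\cE\le-c\,\cE^2/M_0$. \qed

\medskip\noindent
{\it Lemma 5}. The solution exists and obeys (\ref{boot}) up to a finite time $V$ at which $R(V)=L\sqrt P$.

\medskip\noindent
{\it Proof}. Substituting (\ref{L3a}) into (\ref{screen}), we get
\[
\dot R=-\frac{P}{8R^2}(1+O(\eta))+\frac{2\theta_\Sigma^2}{G_\Sigma}.
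\]
We remove the accretion term by defining $\ell=R\exp\big(-\int_{v_0}^v2\theta_\Sigma^2(G_\Sigma R)^{-1}dv'\big)$.
By Lemma 4 the exponent is $O(\delta^2)$. Hence $\ell\le R$, $\ell=R(1+o(1))$, and
\begin{equation}
\frac{d\ell^3}{dv}=-\frac{3P}{8}(1+O(\eta))\in\Big[-\frac P2,-\frac P3\Big]. \label{ell}
\end{equation}
We now improve each inequality in (\ref{boot}), except the lower bound on $R$.

Equation (\ref{ell}) gives $R\le1+o(1)$ and $v\le(3+o(1))/P$.
If $R\ge1/2$, then $\cE\le\delta^2\le\delta R/2$.
If $R\le1/2$, then (\ref{ell}) shows that $v-v_0\ge1/P$, and (\ref{decay}) gives
\begin{equation}
\cE\le CM_0P . \label{late}
\end{equation}
This is again at most $\delta R/2$, because $\delta R\ge P^{3/5}$.
Next, $a_r>0$ and $|\phi|\le\delta$, so (\ref{Dy}) gives $|y|\le K$.

It remains to estimate $q$, which carries the outgoing Hawking flux.
Put $\beta=(\ell^3+Pr/3)^{-1/3}$. We claim that $|q|<P^{-1/10}+3\beta$, which holds at $v=v_0$.
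Since $a$ increases with $r$ to $\bar a=1$, equation (\ref{ell}) gives $D(\ell^3+Pr/3)\le-P/6$, that is, $D\beta\ge P\beta^4/18$.
Also $3\beta\ge2/r$, because $\ell\le r$ and $P\le r^2$.
Consider the first point on an outgoing ray at which $|q|=P^{-1/10}+3\beta$.
There $D(|q|-3\beta)\ge0$, whereas (\ref{Dq}) and Lemma 3 give
\[
2D(|q|-3\beta)\le-\frac{3R\beta}{4r^2}-\frac{P\beta^4}{3}+\frac{o(1)}{r^2}.
\]
If $Pr\le R^3$, then $R\beta\ge c$.
If $Pr\ge R^3$, then $P\beta^4\ge cP^{-1/3}r^{-4/3}\ge c/r^2$.
In both cases the right hand side is negative, a contradiction.
Thus $|q|\le P^{-1/10}+5(R^3+Pr)^{-1/3}$.

Lemma 3 and (\ref{boot}) supply the hypotheses of Lemma 1.
So the solution continues, with (\ref{boot}), as long as $R>L\sqrt P$.
By (\ref{ell}) this cannot last until $v=4/P$. \qed
\medskip

We return to the dynamical horizon.
By (\ref{L3a}), $a_\Sigma=-P\kappa_\Sigma/R$ is negative and $O(\epsilon)$.
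Since $a_r\ge R/2r^2$, the function $a$ has exactly one zero on each cone in $\cD$, at
\begin{equation}
2M(v)=R(v)\,(1+O(\epsilon)). \label{MR}
\end{equation}
This zero depends smoothly on $v$, and $ra_r=1+O(\eta)$ there.
To use (\ref{DH}) we need the quantum flux $W$ on the horizon.

\medskip\noindent
{\it Lemma 6}. On the dynamical horizon $W=-(1+O(\eta))/8R^2$.

\medskip\noindent
{\it Proof}. By (\ref{comm}), $W_r=D\kappa_r+(\frac12a_r-\kappa)\kappa_r$ and $Da_r+(\frac12a_r-\kappa)a_r=Z_r+a\kappa_r$.
Using (\ref{kr}), (\ref{tr}) and (\ref{Dy}), we find
\begin{align}
W_r&=-\frac{Z_r}{r}+\frac{3aa_r}{2r^2}+\frac2{r^2}\Big[\frac{\theta^2+2a\zeta\theta}{r}+\kappa\zeta\theta-\zeta D\theta\Big], \label{Wr}\\
(D\theta)_r&=-\frac{\zeta(Z+\kappa a)}{2r}+\frac{2a\theta+a^2\zeta}{4r^2}. \label{Dtr}
\end{align}
By (\ref{outer}), $W$, $Z$ and $D\theta$ vanish on $\Cout$.
Let $W_*$ be the maximum of $|W|$ on the cone.
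Equation (\ref{Z}) gives $|Z|\le(o(1)+PW_*)/R$.
Then (\ref{Dtr}) and (\ref{L3c}) give $|D\theta|\le o(1)(1+PW_*)/R$.
We integrate (\ref{Wr}) inwards, treating its first term by parts, and obtain
\[
\bigg|W(r)+\int_r^{\bar r}\frac{3aa_r}{2r'^2}dr'\bigg|\le C\epsilon W_*+\frac{o(1)}{R^2}.
\]
The integral is $O(R^{-2})$ by Lemma 3, so $W_*\le C/R^2$.
At $r=2M$, by Lemma 3 and (\ref{MR}), the integral equals
\[
\frac32\int_R^\infty\Big(1-\frac Rr\Big)\frac{R}{r^4}dr+\frac{O(\eta)}{R^2}=\frac{1+O(\eta)}{8R^2}.
\]
This proves the lemma. \qed
\medskip

We can now state the main result, in arbitrary units of length and with $P=N\hbar/12\pi$.

\medskip\noindent
{\bf Theorem}. {\it There are absolute constants $L,C,c>0$ with the following property.
Take any data satisfying (D1) and (D2), with initial Bondi mass $M_0$ and final classical black hole mass $M_f$.
For all sufficiently small $P$ there are times $v_0<V$, with $v_0/V\to0$ as $P\to0$, such that the solution of (\ref{evol}) and its constraints is smooth on $\cD$ for $v_0\le v\le V$ and in the past of this region.
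In this region there is exactly one dynamical horizon $r=2M(v)$. It has $M(v_0)=M_f(1+o(1))$ and $M(V)\le L\sqrt P$, and the following statements hold uniformly on $[v_0,V]$.

(i) The mass obeys
\begin{equation}
\frac{dM}{dv}=-\frac{N\hbar}{768\pi M^2}\,(1+\Delta)+\cF,\qquad
|\Delta|\le C\frac{P}{M^2}\ln\frac{M^2}{P}+o(1), \label{main}
\end{equation}
where the scalar flux $\cF$ satisfies
\begin{equation}
0\le\cF\le\frac{CM_0}{v-v_0},\qquad \int_{v_0}^V\frac{\cF}{M}\,dv=o(1). \label{flux}
\end{equation}

(ii) The mass and the lifetime are
\begin{equation}
M(v)^3=M_f^3\,(1+o(1))-\frac{N\hbar}{256\pi}\,v,\qquad V=\frac{256\pi M_f^3}{N\hbar}\,(1+o(1)). \label{life}
\end{equation}

(iii) The horizon is timelike except on a set of times of measure $o(1)V$. It is timelike whenever $M^2\le cM_f^3/M_0$.

(iv) On the last cone $v=V$, for all $R\le r\le\bar r$,
\begin{equation}
|G-1|+|a-1|\le C\Big(\frac{P}{r^2}\Big)^{1/3}+o(1),\qquad \phi=o(1). \label{flat}
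\end{equation}}

\noindent
{\it Proof}. We keep the unit $2M_f=1$. Existence and the end values of $M$ follow from (\ref{start}), Lemma 5 and (\ref{MR}).

(i) Insert Lemma 6 into (\ref{DH}) and put $\cF=\theta^2/ra_r$.
Since $P/64=N\hbar/768\pi$, this gives (\ref{main}).
By Lemma 4, $\cF\le CR\cB\le C\cE$, and (\ref{flux}) follows from (\ref{decay}).

(ii) By (\ref{ell}), $P\,dv\le9\ell^2|d\ell|$. Hence $\int P\eta\,dv\le CP\ln(1/P)+o(1)=o(1)$.
Integrating (\ref{ell}) and using $Pv_0=o(1)$, we get $\ell^3=1-3Pv/8+o(1)$.
By (\ref{MR}), $8M^3=\ell^3+o(1)$. This proves the first formula, and the second follows by putting $v=V$.

(iii) If $\dot M\ge0$, then (\ref{main}) gives $\cF\ge P/128M^2$, so $\cF/M\ge cP$.
By (\ref{flux}) such times have measure $o(1)/P$.
If $M^2\le c/M_0$ with $c$ small, then $R\le1/2$, because $M_0\ge1/2$.
Then (\ref{late}) gives $\cF\le CM_0P<P/128M^2$, and so $\dot M<0$.

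(iv) By (\ref{boot}), $|q|\le2P^{-1/10}+6(Pr)^{-1/3}$.
Integrating (\ref{nur}) from $r$ to $\bar r$ gives $|G-1|\le C(P/r^2)^{1/3}+o(1)$.
From $ra=\int_R^rG\,dr'-P\kappa$ we obtain the same bound for $|a-1|$, with an additional term $CR/r$.
At $v=V$ this term is at most $CL(P/r^2)^{1/3}$, and $L$ is an absolute constant. Finally $\phi^2\le\cE=o(1)$. \qed
\medskip

Two limiting cases can be read off.
For $M^2\gg P$ the correction $\Delta$ is small, and the quantum term in (\ref{main}) is the inverse square law.
For $M^2\ll M_f^3/M_0$ the scalar flux is negligible in comparison, by (\ref{late}), so the rate no longer depends on how the hole was formed.
In this last stage (\ref{ell}) shows that $M$ is comparable to $[P(V-v)]^{1/3}$ until it reaches Planck order.

\section{Conclusion and Discussions}\label{sec5}

We have obtained the mass of an evaporating dynamical horizon from the full nonlinear field equations of the spherical Einstein--scalar system with the Polyakov source.
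The classical collapse enters the leading order of the result (\ref{life}) through the single number $M_f$.
The hole shrinks to a size that is independent of the data, and outside this size the final metric is nearly flat.

In comparison with \cite{Saw}, the Vaidya form of the metric is here only a choice of coordinates, and the flux on the horizon is computed from the solution.
Statement (iv) gives a precise version of the Minkowski final state proposed there.
We do not find the rate $\dot M\propto-1/\ln M$ for large masses, or the linear vanishing of the mass, which were reported in that work for a different source.
In the present model both are replaced by the scaling of Page \cite{Page}.
In comparison with the numerical work \cite{AP}, the theorem covers the whole evaporation down to Planck order and needs no special choice of pulse.
It also shows that the scalar tail can mask the quantum flux only during a vanishing fraction of the lifetime.

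The result has three limits.
First, it is a theorem about the Polyakov model.
The classical field scatters exactly, but the quantum fields have no greybody factors or higher partial waves, so the coefficient in (\ref{main}) is the two-dimensional one.
The source is in this respect less complete than those of \cite{dRM,LT}, where the solution is perturbative or numerical.
Second, the threshold for $P$ and the terms $o(1)$ depend on the data, and we have given no rate for them.
In particular the theorem is not uniform near the threshold of black hole formation.
Third, we have not followed the solution inside $\Sigma$ or beyond $v=V$.
The equations become singular at $r^2=P$, and the fate of the remaining core of Planck size is not decided here.

\end{document}
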